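\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem*{result}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\newenvironment{numlist}{\begin{enumerate}%
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}}{\end{enumerate}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\Ds}{{\mathcal D}}
\newcommand{\ab}{{\mathfrak t}}
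\newcommand{\tor}{{\mathfrak k}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fw}{{\mathfrak w}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Con}{\mathrm{Con}_0}
\newcommand{\tCon}{\widetilde{\mathrm{Con}}_0}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\st}{\mathrel{|}}
\newcommand{\Lam}{\Lambda}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Orderability of toric contact manifolds]
{Orderability and contact equivalence\\ of toric contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that a toric contact manifold of Reeb type is
orderable unless the compact facets of an associated Newton polyhedron are
unimodular simplices. In dimension five we prove the converse, and classify
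the non-orderable manifolds up to contactomorphism. We also find, in any
codimension, compact contact manifolds with infinitely many inequivalent toric
structures of Reeb type.
\end{abstract}

\maketitle

\section*{Introduction}

A toric contact manifold may be studied with or without its torus. With the
torus, the theory is combinatorial. A compact toric contact manifold of Reeb
type is determined by a polyhedral cone~\cite{BG,Lerman-toric}, and Apostolov,
Calderbank, Gauduchon and Legendre~\cite{ACGL} have shown that for
distributions of higher codimension, the place of this cone is taken by a
labelled polytope in a grassmannian. Without the torus, much less is known,
even in codimension one. We consider two basic questions. How much of the
combinatorics does the contact structure remember? Which cones give contact
manifolds that are rigid in the sense of contact topology?

Regarding the first question, a compact symplectic manifold has only finitely
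many inequivalent toric structures~\cite{KKP,McDuff-toric}. In contact
geometry, finite families of toric structures of Reeb type on one manifold
were found by Lerman~\cite{Lerman-tori} and by Boyer and
Pati~\cite{Boyer,BP}, while contact homology distinguishes many
others~\cite{AbMa}. Infinite families exist on overtwisted
$3$-manifolds~\cite{Lerman-cuts}, but these are not of Reeb type. To our
knowledge, finiteness in the Reeb type case has been open.

The second question is made precise by Eliashberg and Polterovich~\cite{EP}. A
contact manifold is \emph{orderable} if it has no contractible loop of
contactomorphisms with positive hamiltonian. In this case positivity defines a
partial order on the universal cover of the contactomorphism group. Real
projective spaces and lens spaces are orderable~\cite{Givental-Maslov,GKPS},
as are prequantizations of monotone toric manifolds under various further
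hypotheses~\cite{BKK,BZ,Tervil}. On the other hand, Eliashberg, Kim and
Polterovich~\cite{EKP} showed that spheres of dimension at least three, and
more generally boundaries of $2$-subcritical Weinstein domains, are not.
Hedicke and Shelukhin~\cite{HS} have found further non-orderable manifolds,
including $\Sph^1\times\Sph^2$.

We find that both questions lead to the same condition. Let $\sigma$ be the
dual of the moment cone, and let $e_s:s\in\cS$ be the primitive generators of
its rays. We call $\sigma$ \emph{canonically smooth} if the vertices of each
compact facet of the Newton polyhedron $\conv\{e_s\}+\sigma$ form a basis of
the lattice. For instance, the prequantization of $\C P^1\times\C P^1$ in the
class $(a,b)$, with $a\geq b$, has this property exactly when $a>b=1$.

The paper is organized as follows. After recalling the cone construction
in~\S\ref{s:cones}, we introduce the Newton polyhedron and our main examples
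in~\S\ref{s:newton}, and review positive paths in~\S\ref{s:paths}.

Section~\ref{s:rigid} concerns rigidity. A toric contact manifold of Reeb type
is the quotient of an intersection of quadrics in flat space, one of the
higher codimension contact manifolds of~\cite{ACGL}, so its contact isotopies
can be lifted to flat space. In~\S\ref{s:euler} we use generating functions,
in the manner of Givental~\cite{Givental-toric}, to convert a positive
contractible loop into a relation between equivariant Euler classes. No
monotonicity is assumed, and it is essential that the relation holds over the
integers. In~\S\ref{s:mult} we show that it forces a Newton multiplicity to be
the same in every characteristic, and deduce that $\sigma$ is canonically
smooth.

Section~\ref{s:flexible} concerns flexibility. We give an elementary criterion
for non-orderability in~\S\ref{s:compress}. Then in~\S\ref{s:split} we show
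that certain decompositions of a cone are realized by subcritical Weinstein
cobordisms. In dimension five these suffice to take apart every canonically
smooth cone, as we prove in~\S\ref{s:five}. The outcome is the following.

\begin{result} Let $(N,\Ds)$ be a compact connected toric contact manifold of
Reeb type, codimension one and dimension at least three, with cone $\sigma$.
\begin{numlist}
\item If $\sigma$ is not canonically smooth, then $N$ is orderable, and every
contactomorphism contact isotopic to the identity has a translated point with
respect to every contact form.
\item If $\dim N=5$, then $N$ is non-orderable if and only if $\sigma$ is
canonically smooth. The non-orderable manifolds bound subcritical Weinstein
domains, and are classified up to contactomorphism by $b_2(N)$ and the
divisibility of $c_1(\Ds)$. Each one with $b_2(N)\geq2$ has infinitely many
inequivalent toric structures of Reeb type.
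\end{numlist}
Furthermore, for any $\ell\geq1$ and $m\geq\ell+1$, there is a compact simply
connected contact manifold of dimension $2m+\ell$ and codimension $\ell$ with
infinitely many inequivalent toric structures of Reeb type.
\end{result}

This combines Theorems~\ref{t:orderable},~\ref{t:five} and~\ref{t:infinite}.
Part (i) applies to every toric Sasaki--Einstein manifold other than a
standard contact sphere. The last assertion, proved in~\S\ref{s:infinite},
shows that a contact manifold does not determine the grassmannian image
of~\cite{ACGL}, even up to finitely many choices.

In dimension seven and above we prove the converse to (i) only under a
stronger hypothesis on $\sigma$. This already yields non-orderable manifolds
with no Stein filling (Example~\ref{e:nonStein}), but we do not know whether
the converse holds in general.

\section{Toric contact manifolds and their cones}

\subsection{Good cones}\label{s:cones}

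Until~\S\ref{s:infinite}, contact manifolds are compact, connected,
cooriented and of codimension one. Let $\T=\ab/\Lam$ be a torus of dimension
$n\geq2$. An effective contact action of $\T$ on a $(2n-1)$-manifold is
\emph{toric}, and has \emph{Reeb type} if some element of $\ab$ acts by a
vector field everywhere transverse to the contact distribution.

\begin{defn} Let $\sigma\sub\ab$ be a strictly convex $n$-dimensional rational
polyhedral cone, whose rays have primitive generators $e_s\in\Lam$, $s\in\cS$.
We say $\sigma$ is \emph{good} if the generators lying in any proper face
belong to a basis of $\Lam$. We denote the dual cone by $\cC\sub\ab^*$.
\end{defn}

Let $\Z_\cS\sub\R_\cS\sub\C_\cS$ be the free modules on $\cS$, and define
$\be\colon\R_\cS\to\ab$ by $\be(\xi)=\sum\xi_se_s$. We write
$\one=(1,\ldots,1)\in\Z_\cS$. Let $K$ be the (possibly disconnected) kernel of
$\R_\cS/\Z_\cS\to\T$, with Lie algebra $\tor=\ker\be$. For $\xi\in\R_\cS$, let
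$\exp\xi$ act on $\C_\cS$ by $z_s\mapsto e^{2\pi i\xi_s}z_s$. This action
preserves the Liouville form $\tau=\frac12\ip{iz,dz}$, where
$\ip{\cdot,\cdot}$ is the real inner product, and $K$ has momentum map
\[
P\colon\C_\cS\to\tor^*,\qquad \ip{P(z),\lambda}=\pi\sum_s\lambda_s|z_s|^2.
\]
If $\sigma$ is good, $K$ acts freely on the manifold
\[
Z=\{z\in\C_\cS\st P(z)=0,\ \pi|z|^2=1\},
\]
cf.~\cite[\S3.2]{ACGL}, and $\tau$ descends to a contact form $\eta$ on
$N_\sigma:=Z/K$. The symplectization of $N_\sigma$ is
$(P^{-1}(0)\setminus0)/K$. Its momentum map $\mu$ is given by
$\ip{\mu,e_s}=\pi|z_s|^2$, and identifies its orbit space with
$\cC\setminus0$. The Reeb flow $\rho^t$ of $\eta$ is induced by $\exp(t\one)$,
so $\rho^1$ is the identity.

We use the following facts from~\cite{AbMa,BG,Lerman-toric,Lerman-homotopy}.
\begin{numlist}
\item Every toric contact manifold of Reeb type is isomorphic to $N_\sigma$
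for a good cone $\sigma$. For $n\geq3$, any toric contact manifold with moment
cone $\cC$ is isomorphic to $N_\sigma$.
\item $\pi_1(N_\sigma)=\Lam/\be(\Z_\cS)$, and $c_1(\Ds)$ is torsion if and
only if the $e_s$ lie in an affine hyperplane.
\item If $n\geq3$ and $N_\sigma$ is simply connected, then
$H_2(N_\sigma,\Z)\cong\tor\cap\Z_\cS$, and $c_1(\Ds)$ is the linear form
$b\mapsto\sum_sb_s$ on this lattice.
\end{numlist}

There is also a holomorphic description. The affine toric variety
$X_\sigma=\Spec\C[\cC\cap\Lam^*]$ is smooth away from its vertex, because
$\sigma$ is good. We write $\chi^y$ for the monomial with exponent $y$.

\begin{lemma}\label{l:link} Suppose $n\geq3$, let $y_1,\ldots,y_k$ be nonzero
generators of the semigroup $\cC\cap\Lam^*$, and let
$\nu=\sum_j|\chi^{y_j}|^2$. Then each positive level set of $\nu$ in
$X_\sigma$, with its maximal complex distribution, is contactomorphic to
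$N_\sigma$.
\end{lemma}
\begin{proof} An interior vector $\xi$ of $\sigma$ generates a flow which
multiplies $\chi^y$ by $e^{t\ip{y,\xi}}$; we call its generator an \emph{Euler
field}. It increases $\nu$, which is proper and strictly plurisubharmonic. The
level sets are therefore toric contact manifolds. The momentum map is a
multiple of $\sum_j|\chi^{y_j}|^2y_j$, whose image is
$\cC$~\cite[\S4.2]{Fulton}, so (i) applies.
\end{proof}

\subsection{The Newton polyhedron}\label{s:newton}

The \emph{Newton polyhedron} of a good cone $\sigma$ is
$\Gamma=\conv\{e_s\st s\in\cS\}+\sigma$. Its vertices are the $e_s$. Its
compact faces are the subsets on which an interior point of $\cC$ attains its
minimum, and the cones over them subdivide $\sigma$. For such a face $\Theta$,
we write $s\in\Theta$ if $e_s\in\Theta$.

\begin{defn} A good cone is \emph{canonically smooth} if the vertices of each
compact facet of $\Gamma$ form a basis of $\Lam$.
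\end{defn}

To explain the name, note that the subdivision defines the small modification
of $X_\sigma$ whose canonical class is relatively ample. The condition says
that this variety is smooth.

\begin{lemma}\label{l:wall} A good cone $\sigma$ is canonically smooth if and
only if it has a subdivision into cones generated by bases of $\Lam$, chosen
among the $e_s$, with the following property. For each interior wall, the
remaining generators $e',e''$ of the two adjacent cones satisfy
\begin{equation}\label{eq:wall}
e'+e''=\textstyle\sum_s a_se_s\quad\text{with}\quad\sum_sa_s\geq3,
\end{equation}
where the sum is over the generators of the wall.
\end{lemma}
\begin{proof} Given a subdivision by bases, let $\varphi$ be the piecewise
linear function with $\varphi(e_s)=1$. The linear piece with value $1$ on $e'$
and on the generators of the wall has value $\sum a_s-1$ on $e''$.
Thus~\eqref{eq:wall} says that $\varphi$ is strictly concave across each wall.
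This holds exactly when $\{\varphi\geq1\}$ is convex, hence equal to $\Gamma$,
and the given cones are the cones over its compact facets.
\end{proof}

In particular, if $\sigma$ is canonically smooth, $N_\sigma$ is simply
connected. Moreover, either there is no interior wall and $N_\sigma$ is the
standard sphere, or $c_1(\Ds)$ is nonzero on the relation~\eqref{eq:wall}.

\begin{ex}\label{e:chain} Let $n\geq3$ and $k\geq0$, and let
$a=(a_1,\ldots,a_k)$ be positive integers. Starting from a basis
$v_0,v_1,w_1,\ldots,w_{n-2}$ of $\Lam$, define $v_2,\ldots,v_{k+1}$ by
\begin{equation}\label{eq:chain}
v_{j-1}+v_{j+1}=2v_j+a_jw_1+w_2+\cdots+w_{n-2},\qquad1\leq j\leq k.
\end{equation}
We call the cone $\sigma(a)$ generated by all the $v_j$ and $w_i$ a
\emph{chain}. Each set $B_j=\{v_j,v_{j+1},w_1,\ldots,w_{n-2}\}$ is a basis of
$\Lam$. Let $y_0\in\cC\cap\Lam^*$ be equal to $1$ on every $v_j$ and to $0$ on
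every $w_i$.

If $x\in\ab^*$ is nonnegative on the $w_i$, the sequence $\ip{x,v_j}$ is
strictly convex, unless $x$ vanishes on all the $w_i$, in which case it is
affine. It follows that the elements of the dual basis of $B_j$ corresponding
to the $w_i$ lie in $\cC$. It also follows that those $v_j$ and $w_i$ which
are annihilated by a given nonzero $x\in\cC$ lie in a single $B_j$. Hence
$\sigma(a)$ is good, and its ray generators are the $v_j$ and $w_i$.

Modulo the $w_i$, the $v_j$ generate a planar fan. The union of the cones on
the $B_j$ is the region over this fan where each $w_i$-coordinate is at least
a certain convex function. This union is convex, so it is $\sigma(a)$. By
Lemma~\ref{l:wall}, $\sigma(a)$ is canonically smooth. The
relations~\eqref{eq:chain} form a basis of $H_2(N_{\sigma(a)},\Z)\cong\Z^k$,
in which
\begin{equation}\label{eq:c1}
c_1(\Ds)=-(a_1+n-3,\ldots,a_k+n-3).
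\end{equation}
\end{ex}

\subsection{Positive paths}\label{s:paths}

Let $\Con$ be the identity component of the contactomorphism group of
$N=N_\sigma$, and let $\tCon$ be its universal cover. We also regard the flow
$\rho^t$ as a one-parameter subgroup of $\tCon$. The \emph{hamiltonian} of a
path $\gamma_t$ is $h_t=\eta(\dot\gamma_t)\circ\gamma_t^{-1}$, and the path is
\emph{positive} or \emph{nonnegative} if $h_t$ is. If
$\gamma_t^*\eta=f_t\eta$, and $\gamma'_t$ has hamiltonian $h'_t$, then
$\gamma_t\gamma'_t$ has hamiltonian
\begin{equation}\label{eq:product}
h_t+(f_th'_t)\circ\gamma_t^{-1}.
\end{equation}
For $\phi,\psi\in\tCon$, we write $\phi\leq\psi$ if there is a nonnegative
path from $\phi$ to $\psi$. This relation is transitive and bi-invariant, and
a pointwise inequality between hamiltonians implies the same inequality
between their time one maps~\cite{EP}. We say $N$ is \emph{orderable} if there
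is no positive path in $\tCon$ from $1$ to $1$.

A \emph{discriminant point} of a contactomorphism $\phi$ is a fixed point at
which $\phi^*\eta=\eta$, i.e., the image of a fixed point of the lift of
$\phi$ to the symplectization. Given a contact form with Reeb flow $R^t$, a
\emph{translated point} of $\phi$ is a discriminant point of $R^t\phi$ for
some $t$~\cite{Sandon}. On spheres, translated points need not
exist~\cite{Cant}.

\begin{defn} A piecewise smooth path $\gamma_r$ is \emph{admissible} if, on
each closed smooth piece, its hamiltonian at time $r$ is positive at every
discriminant point of $\gamma_r$.
\end{defn}

\begin{lemma}\label{l:admissible} Suppose that $N$ is not orderable, or that
some $\phi\in\Con$ has no translated point for some contact form. Then for all
small $\eps>0$, there is an admissible path in $\tCon$ from $\rho^\eps$ to
$\rho^{-\eps}$.
\end{lemma}
\begin{proof} If $\gamma_r$, $r\in[0,1]$, is a positive path from $1$ to $1$,
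then $\rho^{(1-2r)\eps}\gamma_r$ is positive for small $\eps$. In the second
case, choose a path $\phi_r$ in $\tCon$ from $1$ to a lift of $\phi$, and
concatenate
\[
R^{rT}\phi_r\,\rho^{(1-r)\eps},\qquad R^{(1-2r)T}\phi_1,\qquad
R^{(r-1)T}\phi_{1-r}\,\rho^{-r\eps}.
\]
The middle piece has no discriminant points. The other two are positive for
large $T$, by~\eqref{eq:product} for the contact form preserved by $R^t$.
\end{proof}

\section{Orderable toric contact manifolds}\label{s:rigid}

\subsection{A relation between Euler classes}\label{s:euler}

Let $u_s$ be the character by which $K$ acts on the coordinate $z_s$. The
symmetric algebra of the character group of $K$ is
\[
R_K=\Z[u_s:s\in\cS]\big/
\bigl(\textstyle\sum_s\ip{y,e_s}u_s:y\in\Lam^*\bigr),
\]
and we write $u^b=\prod_su_s^{b_s}$. The next proof uses generating functions
depending on a parameter in $\tor$, together with the monomial ideals they
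define. These were introduced by Givental~\cite{Givental-toric}, and were
adapted to monotone prequantizations by Tervil~\cite{Tervil}. The properties
of generating functions that we need are proved in Appendix~\ref{a:gf}.

\begin{prop}\label{p:euler} Let $\eps\in(0,1)$ be such that $\rho^\eps$ has no
fixed points, and suppose there is an admissible path in $\tCon$ from
$\rho^\eps$ to $\rho^{-\eps}$. Then for some integer $L>0$ there is a finite
relation
\begin{equation}\label{eq:relation}
u^{L\one}=\sum_bc_b\,u^{L\one+b}\quad\text{in }R_K,
\end{equation}
in which $c_b\in\Z$, $b\in\Z_\cS$, $b_s\geq-L$, and each $\be(b)$ lies in the
interior of $\sigma$.
\end{prop}
\begin{proof} \emph{Step 1: a family of isotopies.} Put
$\phi_{0,t}=\rho^{\eps t}$ for $t\in[0,1]$. Over each successive smooth piece
$\gamma_r$, $r\in[r_0,r_1]$, of the admissible path, put
\[
\phi_{r,t}=\gamma_{r_0+t(r-r_0)}\gamma_{r_0}^{-1}\phi_{r_0,t}.
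\]
The final isotopy is homotopic to $\rho^{-\eps t}$ with fixed endpoints, and
we append such a homotopy. After rescaling $r$, we have isotopies
$\phi_{r,t}$ starting at the identity, piecewise smooth in $r\in[0,1]$, with
\[
\phi_{0,t}=\rho^{\eps t},\qquad\phi_{1,t}=\rho^{-\eps t}.
\]
The path $r\mapsto\phi_{r,1}$ is still admissible, since $\rho^{-\eps}$ has no
fixed points. Derivatives in $r$ will be taken on each closed smooth piece
separately.

\smallskip\emph{Step 2: lifting to flat space.} Extend $Z\to N$ to a map $p$
on a conical neighbourhood of $Z$ in $\C_\cS\setminus0$, and choose a cutoff
function $\kappa$ supported there and equal to $1$ near $Z$. We take both to
be invariant under $K$ and dilations. Fix $o\in N$, and associate to a
function $h$ on $N$ the hamiltonian
\[
\tilde h=\pi|z|^2\bigl(\kappa\;h\circ p+(1-\kappa)h(o)\bigr)
\]
on $\C_\cS\setminus0$. Applying this to the hamiltonian of each isotopy
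$t\mapsto\phi_{r,t}$, we obtain homogeneous $K$-equivariant symplectomorphisms
$\tilde\phi_{r,t}$. They preserve $P$, and they induce the lifts of
$\phi_{r,t}$ to the symplectization. Also
$\tilde\phi_{0,t}=\exp(\eps t\one)$ and $\tilde\phi_{1,t}=\exp(-\eps t\one)$.

Let $H_r=\tau(\partial_r\tilde\phi_{r,1})\circ\tilde\phi_{r,1}^{-1}$. On $Z$,
this is the pullback of the hamiltonian of $r\mapsto\phi_{r,1}$. Consider the
compact set of $(r,z)$ with $\pi|z|^2=1$ and $\tilde\phi_{r,1}(z)\in Kz$. Its
points with $P(z)=0$ lie over discriminant points, so $H_r(z)>0$ there. By
compactness and homogeneity, there is a constant $C$ such that
\begin{equation}\label{eq:speed}
H_r(z)+C|P(z)|>0\quad\text{whenever }z\neq0\text{ and }
\tilde\phi_{r,1}(z)\in Kz.
\end{equation}

\smallskip\emph{Step 3: moving the positive set.} Let $B'\sub B$ be the closed
balls about $0$ in $\tor$ with radii $C+1$ and $2C+2$. Choose $M=2L+1$ so
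large that Lemma~\ref{l:gf} applies to the maps
\[
\exp(\lambda/M)\,\tilde\phi_{r,j/M}\,\tilde\phi_{r,(j-1)/M}^{-1},
\qquad1\leq j\leq M,
\]
for all $r\in[0,1]$ and $\lambda\in B$. Their composite is
$\exp(\lambda)\tilde\phi_{r,1}$. We obtain $K$-invariant functions
$F_r(\lambda,\cdot)$ on $E=(\C_\cS)^M$, homogeneous of degree two. Let $S$ be
the unit sphere of $E$.

We claim that there is a $K$-invariant vector field $\partial_r+Y+X$ on
$[0,1]\times B\times S$, with $Y$ tangent to $B$, $|Y|\leq C$, and $X$ tangent
to $S$, along which $F$ has positive derivative wherever $F=0$. The conditions
are convex and $F$ is $C^1$. Using a partition of unity and averaging over
$K$, it therefore suffices to find $Y$ and $X$ at one point with $F=0$. There,
the gradient of $F$ along $E$ is tangent to $S$, by homogeneity. If it is
nonzero, we take $X$ to be a large multiple of it, and $Y=0$. If it is zero,
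Lemma~\ref{l:gf} gives a nonzero fixed point $z$ of
$\exp(\lambda)\tilde\phi_{r,1}$ with $\partial_rF=H_r(z)$ and
$\partial_\lambda F=P(z)$. Then~\eqref{eq:speed} provides $Y$, and we take
$X=0$.

Trajectories starting in $B'\times S$ remain in $B\times S$, and once $F$ is
positive along a trajectory it stays positive. Flowing from $r=0$ to $r=1$
thus gives a continuous $K$-equivariant map
$\Psi\colon B'\times S\to B\times S$. It moves $\lambda$ by at most $C$, and
sends $\{F_0>0\}$ into $\{F_1>0\}$.

\smallskip\emph{Step 4: the Euler class.} By Lemma~\ref{l:gf}(iii), the
functions $F_0(\lambda,\cdot)$ and $F_1(\lambda,\cdot)$ are hermitian forms,
diagonal in one basis of weight vectors. The positive space of
$F_0(\lambda,\cdot)$ has Euler class
$u^{L\one+\lceil\lambda+\eps\one\rceil}$, where the ceiling is taken in each
coordinate. The positive space $E'$ of $F_1(0,\cdot)$ has Euler class
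$u^{L\one}$.

Let $A_\lambda$ be the positive part of the hermitian operator representing
$F_0(\lambda,\cdot)$, which depends continuously on $\lambda$. Put
\[
U=E\setminus\textstyle\bigcup_{\lambda\in B'}\ker A_\lambda.
\]
This is the complement of finitely many coordinate subspaces. For
$(\lambda,x)\in B'\times U$, write
$\Psi(\lambda,A_\lambda x/|A_\lambda x|)=(\lambda',x')$, so that
$F_1(\lambda',x')>0$. If $\lambda'=0$, the orthogonal projection $x''$ of $x'$
to $E'$ is therefore nonzero. Thus $(\lambda',x'')$ is a nowhere vanishing
equivariant section of the bundle with fibre $\tor\oplus E'$ over
$B'\times U$.

On $\partial B'\times U$ we have $|\lambda'-\lambda|\leq C<|\lambda|$, so the
linear homotopy from this section to $(\lambda,0)$ has no zeros there. Hence
the relative Euler class of $(\lambda,0)$ vanishes in
$H^*_K(B'\times U,\partial B'\times U;\Z)$. This class is the product of the
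orientation class of $(B',\partial B')$ and the Euler class of $E'$. We
conclude that $u^{L\one}=0$ in $H^*_K(U,\Z)$.

\smallskip\emph{Step 5: from cohomology to polynomials.} Choose $D>L|\cS|$.
Let $K$ act on the $s$th factor of $\prod_s(\C^D\setminus0)$ with weight
$u_s$. Its complexification acts freely on this product, and
\[
Q=\bigl(U\times\textstyle\prod_s(\C^D\setminus0)\bigr)/K^\C
\]
is a smooth toric variety. By the usual presentation, the Chow ring of $Q$ is
the quotient of $R_K$ by the classes of the deleted coordinate subspaces.
These are the $u_s^D$, and the $u^{L\one+\lceil\lambda+\eps\one\rceil}$ for
$\lambda\in B'$.

Franz~\cite{Franz} has shown that for any smooth toric variety, compact or
not, the cycle map from the Chow ring to integral cohomology is injective. By
Step~4, $u^{L\one}$ thus vanishes in the Chow ring. The $u_s^D$ have too large
a degree to contribute, so we obtain a relation~\eqref{eq:relation} in which
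each $b$ satisfies $b_s\geq\lambda_s+\eps$ for some $\lambda\in\tor$ and all
$s$. Then $\be(b)=\be(b-\lambda)$ is interior to $\sigma$.
\end{proof}

\subsection{Multiplicities}\label{s:mult}

We now interpret~\eqref{eq:relation}, using a nondegeneracy condition like
that of Kouchnirenko~\cite{Kouch}. For an ideal $\fa$ of finite colength in a
noetherian local ring, let $\mult\fa$ denote its Hilbert--Samuel multiplicity.
We recall three facts about a Cohen--Macaulay local domain $\cO$ and ideals
$\fw\sub\fa$ of finite colength~\cite[\S6.8 and Chapter~11]{HuSw}.
\begin{itemize}
\item If $\fw$ is generated by $\dim\cO$ elements, then $\mult\fw$ is its
colength.
\item (Rees' theorem.) $\fa$ is integral over $\fw$ if and only if
$\mult\fa=\mult\fw$.
\item If $\fa$ is integral over $\fw$, then $\fa$ and $\fw$ generate the same
ideal under every local homomorphism from $\cO$ to a discrete valuation ring.
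The converse holds, and it is enough to test discrete valuation rings of the
fraction field of $\cO$.
\end{itemize}

\begin{prop}\label{p:mult} If a relation~\eqref{eq:relation} holds, then
$\sigma$ is canonically smooth.
\end{prop}
\begin{proof} Let $\cA=\Z[q_s^{\pm1}:s\in\cS]$, and let
$\cB=\cA[\sigma\cap\Lam]$, with monomials $\zeta^v$. Let $\fm$ be the ideal
generated by the $\zeta^v$ with $v\neq0$, and $\fa$ the ideal generated by the
$\zeta^{e_s}$. Let $\fw\sub\fa$ be generated by the $n$ components of
\[
\sum_sq_s\zeta^{e_s}\otimes e_s\in\cB\otimes\Lam.
\]
The substitution $u_s=q_s\zeta^{e_s}$ defines a homomorphism $R_K\to\cB/\fw$.
Hence~\eqref{eq:relation} gives $\zeta^{L\be(\one)}(1-g)\in\fw$, where
$g=\sum_bc_bq^b\zeta^{\be(b)}\in\fm$.

Consider a point of $\Spec\cB/\fw$, with values in a field, at which $g\neq1$.
The $v$ with $\zeta^v\neq0$ are the lattice points of a face of $\sigma$. This
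face is not $\sigma$, since $g\neq1$. It cannot be a nonzero proper face
either, since the generators of such a face are linearly independent over
every field. So $\fm$ vanishes at the point. It follows that $\fm$ is
nilpotent in $\cQ=(\cB/\fw)[(1-g)^{-1}]$, and that $\cQ$ is a finite
$\cA$-module.

Now $\cB$ is flat over $\cA$, and its fibres are normal toric rings, hence
Cohen--Macaulay of dimension $n$. The $n$ generators of $\fw$ therefore form a
regular sequence at the vertex of each fibre. Thus $\cQ$ is flat over
$\cA$~\cite[Corollary to Theorem~22.5]{Mats}, and so is locally free of
constant rank.

For a field $\F$ and $q\in(\F^\times)^\cS$, let $\cO$ be the local ring of
$\F[\sigma\cap\Lam]$ at the vertex, and regard $\fw$ and $\fa$ as ideals of
$\cO$. We have shown that the colength of $\fw$, which is $\mult\fw$, is
independent of $(\F,q)$. So is $\mult\fa$, because $\fa$ is monomial. By Rees'
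theorem, $\fa$ is integral over $\fw$ either for all $(\F,q)$ or for none.

We show that the first alternative holds, by taking $\F=\C$ and $q$ generic.
For a compact face $\Theta$ of $\Gamma$, consider the equation
\begin{equation}\label{eq:face}
\sum_{s\in\Theta}q_s\zeta^{e_s}e_s=0,\qquad
\zeta\in\mathrm{Hom}(\Lam,\C^\times).
\end{equation}
Suppose $\Theta$ has $k$ vertices, spanning a space of dimension $d$. The
linear relations between them form a space of dimension $k-d$. The torus of
$\zeta$ acts on $\C^k$ through a $d$-dimensional group containing the scalars.
Thus the $(q_s)_{s\in\Theta}$ for which~\eqref{eq:face} is solvable form a set
of dimension at most $k-1$. For generic $q$, no equation~\eqref{eq:face} has a
solution over $\C$, nor therefore over any extension of $\C$. A discrete
valuation centred at the vertex restricts on monomials to an interior point of
$\cC$, which is minimal on some compact face $\Theta$. If $\fw$ had larger
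valuation than $\fa$, the leading coefficients of the monomials would
solve~\eqref{eq:face} over the residue field. Hence $\fa$ is integral over
$\fw$.

Consequently, there is no relation $\sum_{s\in\Theta}q_se_s=0$ in
$\Lam\otimes\F$ with all $q_s\neq0$, for any field $\F$ and any compact face
$\Theta$. Indeed, given one, put $q_s=1$ for $s\notin\Theta$, and choose an
interior lattice point $x$ of $\cC$ which is minimal exactly on $\Theta$.
Under the homomorphism $\cO\to\F[[T]]$ with $\zeta^v\mapsto T^{\ip{x,v}}$, the
ideal $\fw$ would vanish to higher order than $\fa$.

Suppose some compact face is not a simplex, and take a minimal such face. It
is not a pyramid, so each vertex lies in the span of the others. This gives a
relation over $\Q$ with no zero coefficient, which is impossible. Thus all
compact faces are simplices. If the vertices of a compact facet do not form a
basis of $\Lam$, they are dependent modulo a prime $p$. A minimal dependent
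subset spans a face, and gives a forbidden relation over $\F_p$.
\end{proof}

Since the Reeb field has no zeros, $\rho^\eps$ has no fixed points for small
$\eps>0$. Lemma~\ref{l:admissible} and Propositions~\ref{p:euler}
and~\ref{p:mult} now yield our first main result.

\begin{thm}\label{t:orderable} If the good cone $\sigma$ is not canonically
smooth, then $N_\sigma$ is orderable, and every element of $\Con$ has a
translated point with respect to every contact form.
\end{thm}

\begin{cor} The conclusions of Theorem~\textup{\ref{t:orderable}} hold if
$N_\sigma$ is not simply connected. They also hold if $c_1(\Ds)$ is torsion
\textup(for instance if $N_\sigma$ has a compatible Sasaki--Einstein
metric\textup), unless $N_\sigma$ is the standard sphere.
\end{cor}

This is immediate from the remarks following Lemma~\ref{l:wall}.

\section{Non-orderable toric contact manifolds}\label{s:flexible}

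\subsection{Compressible orbits}\label{s:compress}

A hamiltonian can be made small by conjugation with a contraction, whereas a
loop is central in $\tCon$. This mechanism appears in various forms
in~\cite{EKP,FPR,HS}. On a toric manifold it can be applied one orbit at a
time.

\begin{defn} A compact set $A\sub N$ is \emph{compressible} if for every
$\eps>0$ there is $\psi\in\Con$ such that $\psi^*\eta=f\eta$ with $f\leq\eps$
on $A$.
\end{defn}
Clearly the image of a compressible set by an element of $\Con$ is
compressible.

\begin{lemma}\label{l:compress} If every $\T$-orbit in $N_\sigma$ has a
compressible neighbourhood, then $N_\sigma$ is not orderable.
\end{lemma}
\begin{proof} Choose a $\T$-invariant partition of unity $h_1,\ldots,h_k$ with
compressible supports, and let $\phi_j^t\in\tCon$ be the flow of $h_j$. The
generic orbits in the symplectization are lagrangian, so these flows commute,
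and $\rho^t=\phi_1^t\cdots\phi_k^t$. The flow $\psi\phi_j^t\psi^{-1}$ has
hamiltonian $(fh_j)\circ\psi^{-1}$, which is at most $1/(k+1)$ for a suitable
$\psi$. Thus $\psi\phi_j^{k+1}\psi^{-1}\leq\rho^1$. Since $\rho^1$ is the
class of a loop, it is central, so $\phi_j^{k+1}\leq\rho^1$. Multiplying these
inequalities gives $\rho^{k+1}\leq\rho^k$. There is thus a nonnegative path
$\gamma_t$ from $1$ to $\rho^{-1}$, and $\rho^t\gamma_t$ is a positive path
from $1$ to $1$.
\end{proof}

For $s\in\cS$, let $\cC_s^\circ$ be the relative interior of the facet
$\cC\cap e_s^\perp$. For $y\in\cC\cap\Lam^*$ with $\ip{y,e_s}=1$, we call
\[
\cU_{s,y}=\cC_s^\circ+\R_{\geq0}\,y
\]
a \emph{unit pyramid}. It is open in $\cC$, and is ruled by half-lines which
are probes in the sense of McDuff~\cite{McDuff-probes}; see~\cite{MP} for the
displacement of orbits in toric contact manifolds. Each $s$ has a unit
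pyramid: choose any $y\in\Lam^*$ with $\ip{y,e_s}=1$, and add a large multiple
of a lattice point in $\cC_s^\circ$.

\begin{prop}\label{p:pyramid} If the interior of $\cC$ is covered by unit
pyramids, then $N_\sigma$ is not orderable.
\end{prop}
\begin{proof} Let $e_s:s\in I$ generate a nonzero proper face of $\sigma$.
Choose $y_s\in\Lam^*$ with $\ip{y_s,e_{s'}}=\delta_{ss'}$ for $s,s'\in I$. Let
$\T'$ be the common kernel of these characters. The part of the
symplectization on which $\ip{\mu,e_s}>0$ for all $s\notin I$ has standard
coordinates $(x,\theta,z)$, with $x\in\bigcap_{s\in I}e_s^\perp$,
$\theta\in\T'$ and $z\in\C_I$, in which
\[
\mu=x+\pi\sum_{s\in I}|z_s|^2y_s,\qquad
\tau=\ip{x,d\theta}+\tfrac12\ip{iz,dz}.
\]
Let $\xi=\be(\one)$, and let $\xi'$ be its projection to the Lie algebra of
$\T'$ along the $e_s$, $s\in I$. The slice $\ip{x,\xi}=1$ is identified with
an open subset of $N_\sigma$, on which $\eta=\tau/\ip{\mu,\xi}$. For
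$c\in\C_I$, the map
\[
T_c(x,\theta,z)=(x,\,\theta-\tfrac12\ip{ic,z}\xi',\,z+c)
\]
preserves the restriction of $\tau$ to the slice. If $A$ is compact and
$T_{tc}(A)$ stays in the coordinate domain for $t\in[0,1]$, then cutting off
the hamiltonian gives an element of $\Con$ equal to $T_c$ near $A$.

First take $I=\{s\}$ and $y_s=y$, where $\cU_{s,y}$ is a unit pyramid. The
part of $N_\sigma$ lying over $\cU_{s,y}$ is given by $x\in\cC_s^\circ$, with
no restriction on $z\in\C$. There
\[
T_c^*\eta=\frac{1+\pi\ip{y,\xi}|z|^2}{1+\pi\ip{y,\xi}|z+c|^2}\;\eta.
\]
Since $\ip{y,\xi}>0$, letting $c\to\infty$ shows that any compact set over
$\cU_{s,y}$ is compressible. Hence the orbits over the interior of $\cC$, and
those over the $\cC_s^\circ$, have compressible neighbourhoods.

Any other orbit has the form $\{x\}\times\T'\times\{0\}$ for some $I$ with
$|I|\geq2$. Take a small $c$ with exactly one vanishing coordinate $c_s$. Then
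$T_c$ moves this orbit into an orbit over $\cC_s^\circ$, so it too has a
compressible neighbourhood. Lemma~\ref{l:compress} now applies.
\end{proof}

\begin{cor}\label{c:chain} For any chain $\sigma(a)$, the manifold
$N_{\sigma(a)}$ is not orderable.
\end{cor}
\begin{proof} Let $x$ be interior to $\cC$, so that the sequence $\ip{x,v_j}$
is positive and strictly convex. If its minimum is attained only at $j$, then
$x-\ip{x,v_j}y_0$ vanishes on $v_j$ and is positive on the other generators.
Thus $x$ lies in the unit pyramid defined by $v_j$ and $y_0$.

Otherwise the minimum is attained at $j$ and $j+1$. Let $y_i\in\cC$ correspond
to $w_i$ in the dual basis of $B_j$. Then
\[
x-\ip{x,w_1}y_1=\ip{x,v_j}y_0+\textstyle\sum_{i\geq2}\ip{x,w_i}y_i
\]
vanishes on $w_1$ and is positive on the other generators. Thus $x$ lies in
the unit pyramid defined by $w_1$ and $y_1$.
\end{proof}

\begin{ex}\label{e:nonStein} Let $v_1,\ldots,v_p,w_1,w_2$ be a basis of
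$\Lam$, and define $v_0$ by $v_0+\cdots+v_p=a(w_1+w_2)$, where $a\geq p+1$.
These vectors generate a good cone $\sigma$. The manifold $N_\sigma$ is the
prequantization of $\C P^p\times\C P^1$ in the class $(a,1)$, which is also
the sphere bundle of $\cO(-a)^{\oplus2}$ over $\C P^p$.

Let $x$ be interior to $\cC$. By symmetry and scaling, we may assume
$1=\ip{x,w_1}\leq\ip{x,w_2}$. Then
\[
\textstyle\sum_i\bigl(\lceil\ip{x,v_i}\rceil-1\bigr)\geq2a-(p+1)\geq a,
\]
so there are integers $0\leq b_i<\ip{x,v_i}$ with sum $a$. Define $y$ by
$\ip{y,v_i}=b_i$, $\ip{y,w_1}=1$ and $\ip{y,w_2}=0$. Then $x$ lies in the unit
pyramid defined by $w_1$ and $y$. Hence $N_\sigma$ is not orderable.

For $p\geq3$, $N_\sigma$ has no Stein filling, by the cup product argument
of~\cite{PP}. Indeed, by the Gysin sequence, the pullback $h$ of the
hyperplane class of $\C P^p$ satisfies $h^p\neq0$ in $H^{2p}(N_\sigma,\Z)$.
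The class $h$ would extend over a Stein filling, and this filling would have
no cohomology in degree $2p>p+2$.
\end{ex}

\subsection{Splitting a cone}\label{s:split}

We refer to~\cite{CE} for Weinstein domains and cobordisms. In dimension $2n$
these are \emph{subcritical} if all handles have index less than $n$.

\begin{defn} A \emph{splitting} of a good cone $\sigma$ consists of good cones
$\sigma_1,\sigma_2$, together with $y\in\cC\cap\Lam^*$ and $v\in\Lam$, such
that $\ip{y,v}=1$, the face $\delta=\sigma\cap y^\perp$ is nonzero, and
\[
\sigma_1\cup\sigma_2=\sigma,\qquad\sigma_1\cap\sigma_2=\delta+\R_{\geq0}\,v.
\]
\end{defn}

A splitting decomposes the polyhedron $\sigma\cap\{y=1\}$ as a Minkowski sum,
and so defines one of Altmann's deformations of $X_\sigma$~\cite{Altmann}. The
point of the condition $\delta\neq0$ is that the deformation retains a circle
action with nonnegative weights.

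\begin{prop}\label{p:split} Suppose $n\geq3$. For any splitting of $\sigma$,
there is a Weinstein cobordism from $N_{\sigma_1}\sqcup N_{\sigma_2}$ to
$N_\sigma$ whose handles have index at most $n-\dim\delta$.
\end{prop}
\begin{proof} We first describe the deformation. Let $\Sigma$ be the semigroup
of $x\in\Lam^*\cap v^\perp$ which are nonnegative on $\delta$. For
$x\in\Sigma$, let $h_i(x)$ be the least integer $k$ such that $x+ky$ is
nonnegative on $\sigma_i$. It exists because $\sigma_i\cap y^\perp=\delta$,
and it is nonnegative because $v\in\sigma_i$. Any segment from $\sigma_1$ to
$\sigma_2$ lies in $\sigma$, and so meets $\sigma_1\cap\sigma_2$, where
$x\geq0$. Hence $x$ is nonnegative on one of the two cones, and
\begin{equation}\label{eq:minkowski}
h_1(x)+h_2(x)=\max\{h_1(x),h_2(x)\}.
\end{equation}
Consider the algebra
\[
\bigoplus_{x\in\Sigma}\zeta^{h_1(x)}(\zeta-t)^{h_2(x)}\chi^x\,\C[\zeta,t].
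\]
In the variables $\zeta$, $\zeta-t$ and $\chi^x$, it is the semigroup algebra
of a rational polyhedral cone. It is therefore generated by $t$, $\zeta$ and
finitely many functions
$f_j=\zeta^{h_1(x_j)}(\zeta-t)^{h_2(x_j)}\chi^{x_j}$ with $x_j\neq0$. It is
free over $\C[t]$, so it defines a flat family of closed subvarieties $X_t$ of
the affine space with coordinates $\zeta,f_j$.

By~\eqref{eq:minkowski}, $X_0=X_\sigma$, with $\zeta=\chi^y$. For $t\neq0$,
inverting $\zeta-t$ identifies $X_t\cap\{\zeta\neq t\}$ with
$X_{\sigma_1}\cap\{\chi^y\neq t\}$. Similarly $X_t\cap\{\zeta\neq0\}$ is
identified with $X_{\sigma_2}\cap\{\chi^y\neq-t\}$. Thus $X_t$ is smooth away
from the two vertices $p_1$ and $p_2$, at which all $f_j$ vanish and $\zeta$
is $0$ and $t$ respectively.

A lattice point $w$ in the relative interior of $\delta$ defines a
$\C^\times$-action on $X_t$. It fixes $\zeta$ and has weight
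$\ip{x_j,w}\geq0$ on $f_j$. In each of the two toric charts, its fixed locus
$X_t^w$ is the orbit closure associated to $\delta$, which has complex
dimension $n-\dim\delta$.

Let $\varphi=|\zeta|^2+\sum_j|f_j|^2$. The family is smooth near the compact
regular level $X_0\cap\{\varphi=1\}$. By Lemma~\ref{l:link} and Gray
stability, $X_t\cap\{\varphi=1\}$ is contactomorphic to $N_\sigma$ for small
$t$. We fix such a $t$, with $0<|t|<1$.

Let $\nu_i$ be the function of Lemma~\ref{l:link} on $X_{\sigma_i}$. Choose
circle invariant cutoff functions $\kappa_i$, equal to $1$ near $p_i$, with
disjoint supports in the toric charts, on which $\varphi<1$ and $\nu_i<1$.
Since $\log\nu_i$ is plurisubharmonic, the invariant function
\[
\psi=\varphi+\eps(\kappa_1\log\nu_1+\kappa_2\log\nu_2)
\]
is strictly plurisubharmonic on $X_t\setminus\{p_1,p_2\}$ for small $\eps>0$.
Along an Euler field of $X_{\sigma_i}$, the derivative of $\log\nu_i$ has a
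positive lower bound, while the derivative of $\varphi$ tends to zero at
$p_i$. For large $A$, the hypersurfaces
\[
\{\theta\varphi+\eps\log\nu_i=-A\},\qquad\theta\in[0,1],
\]
near $p_i$ thus form a smooth family. They are strictly pseudoconvex, and for
$\theta=0$ we have a level set of $\nu_i$. Hence $\{-A\leq\psi\leq1\}$ is a
Stein cobordism from $N_{\sigma_1}\sqcup N_{\sigma_2}$ to $N_\sigma$. After a
$C^2$-small invariant perturbation in its interior, we may assume that $\psi$
restricts to a Morse function on the part of $X_t^w$ in this cobordism.

If $q$ is not a fixed point, then $r\mapsto\psi(e^r\cdot q)$ is strictly
convex, because $\psi$ is invariant and strictly plurisubharmonic. It is
bounded above as $r\to-\infty$, because the weights are nonnegative. Its
derivative is therefore positive, so all critical points of $\psi$ lie in
$X_t^w$. At such a point, the weights on the normal space to $X_t^w$ are all
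positive. By invariance, the hessian of $\psi$ has no mixed terms, and is
hermitian on the normal space, hence positive definite there. Thus $\psi$ is
Morse, with the same indices as its restriction to $X_t^w$. This restriction
is strictly plurisubharmonic, so the indices are at most $\dim_\C X_t^w$.
\end{proof}

When all handles have index at most two, the boundary is determined by its
topology. For $n=3$, the following is in Ding, Geiges and van
Koert~\cite{DGK}.

\begin{lemma}\label{l:subcritical} Let $W$ be a Weinstein domain of dimension
$2n\geq6$ whose handles have index at most two, and whose boundary $(N,\Ds)$
is simply connected. Then $(N,\Ds)$ is determined up to contactomorphism by
$n$, $b_2(N)$ and the divisibility of $c_1(\Ds)$.
\end{lemma}
\begin{proof} Since $W$ is obtained from $N$ by attaching cells of dimension
at least four, the inclusion of $N$ induces isomorphisms on $\pi_1$, $H_2$ and
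$H^2$. Thus $W$ is simply connected, and its reduced homology is free and
concentrated in degree two. By Smale's theorem on minimal handle
decompositions~\cite{Smale} and handle slides, $W$ is built from a ball by
attaching $2$-handles which represent any given basis of $H_2(W,\Z)$. We
choose the basis so that $c_1=(c,0,\ldots,0)$ with $c\geq0$. The attaching
circles are unknotted and unlinked, and their framings are determined by $c_1$
modulo two.

Two domains with the same invariants are therefore related by an orientation
preserving diffeomorphism which respects $c_1$. Their almost complex
structures are then homotopic: the only obstruction lies in the free group
$H^2(W,\Z)$, and twice this obstruction is the difference of the Chern
classes. Finally, two subcritical Weinstein structures on a domain of
dimension greater than four, with homotopic almost complex structures, are
Weinstein homotopic~\cite[Chapter~14]{CE}. Their boundaries are thus
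contactomorphic.
\end{proof}

\begin{cor}\label{c:chain-type} The manifold $N_{\sigma(a)}$ bounds a
Weinstein domain whose handles have index at most two. Up to contactomorphism,
it depends only on $n$, $k$ and the greatest common divisor of the $a_j+n-3$.
\end{cor}
\begin{proof} For $k=0$ we have the standard sphere. For $k\geq1$, the cone
$\sigma(a)$ is the union of $\sigma(a_1,\ldots,a_{k-1})$ and the cone on
$B_k$. With $y=y_0$ and $v=v_k$, this is a splitting with $\dim\delta=n-2$.
Now use Proposition~\ref{p:split} and induction on $k$, followed by
Lemma~\ref{l:subcritical} and~\eqref{eq:c1}.
\end{proof}

\subsection{Dimension five}\label{s:five}

When $n=3$, $\sigma$ is the cone over a polygon, and we index its generators
cyclically by $\Z/d\Z$. If $\sigma$ is canonically smooth, the compact facets
of $\Gamma$ triangulate this polygon by diagonals.

\begin{lemma}\label{l:polygon} If $n=3$, $d\geq4$ and $\sigma$ is canonically
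smooth, then $\sigma$ has a splitting in which $\sigma_1$ and $\sigma_2$ are
canonically smooth and have fewer than $d$ rays.
\end{lemma}
\begin{proof} Let $s$ be an end of a diagonal of the triangulation, and denote
projection along $e_s$ by a bar. The plane cone $\bar\sigma$ has primitive
generators $\bar e_{s-1}$ and $\bar e_{s+1}$. The triangles at $s$ project to
a nontrivial subdivision of $\bar\sigma$ into cones generated by bases of
$\bar\Lam$. If $d=4$, the relation~\eqref{eq:wall} reads
$e_{s-1}+e_{s+1}=ae_s+be_{s+2}$ with $a+b\geq3$. In that case we choose the
end $s$ so that $b\geq2$, and then $\bar e_{s-1},\bar e_{s+1}$ is not a basis.

Suppose first that $\bar e_{s-1},\bar e_{s+1}$ is not a basis. Consider the
compact part of the boundary of the convex hull of
$\bar\sigma\cap\bar\Lam\setminus0$, and the lattice point on it next to
$\bar e_{s+1}$. This point forms a basis with $\bar e_{s+1}$, so it is not
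$\bar e_{s-1}$. The integral linear form $y$ equal to $1$ on this basis is at
least $1$ on the convex hull. In particular the point is irreducible in
$\bar\sigma\cap\bar\Lam$, so it generates a ray of the subdivision. It is thus
$\bar e_j$ for a diagonal $\{s,j\}$ of the triangulation. Let $\sigma_1$ and
$\sigma_2$ be the cones on the two sides of this diagonal. With $v=e_j$, and
$y$ regarded as an element of $\Lam^*$, we have a splitting with
$\delta=\R_{\geq0}e_s$. Both cones are good, and they are canonically smooth
by Lemma~\ref{l:wall}.

Now suppose that $\bar e_{s-1},\bar e_{s+1}$ is a basis, so that $d\geq5$. Any
nontrivial subdivision of $\bar\sigma$ by bases contains the ray through
$\bar e_{s-1}+\bar e_{s+1}$. This vector is therefore $\bar e_j$ for a
diagonal $\{s,j\}$ of the triangulation. Since $d\geq5$, we may assume
$j\neq s-2$, reversing the cyclic order if necessary. Define $y\in\cC$ by
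\[
\ip{y,e_{s-1}}=\ip{y,e_s}=0,\qquad\ip{y,e_{s+1}}=1,
\]
and put $v=e_j$. Then $\ip{y,v}=1$, and $\delta$ is generated by $e_{s-1}$ and
$e_s$. Let $\sigma_1$ be generated by $e_{s-1},e_s,\ldots,e_j$, and $\sigma_2$
by $e_j,\ldots,e_{s-1},e_s$. Their union is $\sigma$, and their intersection
is the cone on $e_{s-1},e_s,e_j$. The first omits $e_{s-2}$ and the second
omits $e_{s+1}$.

The cone $\sigma_2$ is one side of the diagonal $\{s,j\}$, so it is
canonically smooth as before. The cone $\sigma_1$ is the union of the other
side and the cone on $e_{s-1},e_s,e_j$. These three vectors form a basis of
$\Lam$, so $\sigma_1$ is good, and it remains to check~\eqref{eq:wall} on the
wall $\{s,j\}$. The triangle adjacent to this wall on the side of $s+1$ is a
facet of $\Gamma$. The linear form equal to $1$ on it is therefore greater
than $1$ on $e_{s-1}$, as required.
\end{proof}

\begin{thm}\label{t:five} For a toric contact $5$-manifold $N=N_\sigma$ of
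Reeb type, the following are equivalent.
\begin{numlist}
\item $N$ is not orderable.
\item $\sigma$ is canonically smooth.
\item Either $N$ is the standard sphere, or $N$ is simply connected, has
$c_1(\Ds)\neq0$, and bounds a subcritical Weinstein domain.
\end{numlist}
Two such manifolds are contactomorphic if and only if they have the same
second Betti number $k$ and the same divisibility $c$ of $c_1(\Ds)$. Apart
from the sphere, the pairs which occur are those with $k\geq1$ and $c\geq1$.
\end{thm}
\begin{proof} By Theorem~\ref{t:orderable}, (i) implies (ii). Assume (ii). If
$d=3$, then $N$ is the sphere. If $d\geq4$, then Lemma~\ref{l:polygon},
Proposition~\ref{p:split} and induction on $d$ show that $N$ bounds a
Weinstein domain whose handles have index at most two. With the remarks after
Lemma~\ref{l:wall}, this proves (iii).

Assume (iii). By Lemma~\ref{l:subcritical}, Corollary~\ref{c:chain-type}
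and~\eqref{eq:c1}, $N$ is contactomorphic to $N_{\sigma(a)}$, where
$a=(c,\ldots,c)$ has length $k$. Corollary~\ref{c:chain} now gives (i). The
same identification proves the last two assertions.
\end{proof}

\subsection{Toric structures in arbitrary codimension}\label{s:infinite}

We finally allow the distribution $\Ds$ to have rank $2m$ and any codimension
$\ell\geq1$. Following~\cite{ACGL}, $\Ds$ is \emph{contact} if its Levi form
has a nondegenerate component at each point. A \emph{toric structure of Reeb
type} is an effective action of an $(m+\ell)$-torus preserving $\Ds$, for
which there is an $\ell$-dimensional subalgebra $\mathfrak g$ acting
transversally to $\Ds$, and an element of $\mathfrak g^*$ whose component of
the Levi form is everywhere nondegenerate. Two toric structures are
\emph{equivalent} if their tori are conjugate in the contactomorphism group.

\begin{thm}\label{t:infinite} Every non-orderable toric contact $5$-manifold
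of Reeb type and codimension one with $b_2\geq2$ has infinitely many
inequivalent toric structures of Reeb type. For any $\ell\geq1$ and
$m\geq\ell+1$, there is a compact simply connected contact manifold of
dimension $2m+\ell$ and codimension $\ell$ with infinitely many such
structures.
\end{thm}
\begin{proof} Given a toric structure, consider the primitive generators of
the finitely many circles which occur as stabilizers. Let $D$ be the largest
absolute value of a determinant formed from them, relative to the lattice of
the torus. Equivalent toric structures have the same $D$. For a chain, the
vectors $v_0,v_1,v_2,w_2,\ldots,w_{n-2}$ show that $D\geq a_1$.

Fix $n\geq3$, $k\geq2$ and $c\geq1$. There are sequences $a$ with $a_1$
arbitrarily large for which the $a_j+n-3$ have greatest common divisor $c$. By
Corollary~\ref{c:chain-type}, they define toric structures on a single contact
manifold $N$, and $D$ is unbounded on these. For $n=3$, this proves the first
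assertion, by Theorem~\ref{t:five}.

For the second, take $n=m-\ell+2$, and give $N\times(\Sph^3)^{\ell-1}$ the
direct sum of the contact distributions. Each toric structure on $N$, together
with the standard ones on the spheres, gives a toric structure on the product.
It has Reeb type: let $\mathfrak g$ be spanned by the Reeb fields of the
factors, and take the element of $\mathfrak g^*$ equal to $1$ on each of them.
Again $D\geq a_1$ is unbounded.
\end{proof}

\appendix
\section{Homogeneous generating functions}\label{a:gf}

We recall here a standard construction,
cf.~\cite{Allais,Givental-Maslov,Theret}. A \emph{homogeneous
symplectomorphism} of $\C_\cS$ is a diffeomorphism of $\C_\cS\setminus0$
preserving $\tau$, extended by fixing $0$. It commutes with dilations. A path
$\phi_r$ of such maps has the hamiltonian
$H_r=\tau(\partial_r\phi_r)\circ\phi_r^{-1}$, which is homogeneous of degree
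two and generates $\phi_r$ through the vector field $i\nabla H_r$.

\begin{lemma}\label{l:gf} Let $M=2L+1$, and let $\phi_1,\ldots,\phi_M$ be
homogeneous symplectomorphisms which commute with $K$, depend smoothly on
parameters, and are sufficiently $C^1$-close to the identity on the unit
sphere. Then there is a $K$-invariant function $F$ on $(\C_\cS)^M$,
homogeneous of degree two and jointly $C^1$ in the variables and parameters,
with the following properties.
\begin{numlist}
\item The critical points of $F$ are the cyclic sequences $(z_j)$ with
$z_{j+1}=\phi_j(z_j)$. They thus correspond to the fixed points $z_1$ of
$\phi=\phi_M\cdots\phi_1$.
\item At a nonzero critical point, the derivative of $F$ with respect to a
parameter $r$ is $H_r(z_1)$, where $H_r$ is the hamiltonian of $\phi$ as a
path in $r$.
\item If every $\phi_j$ is $\exp(\xi/M)$, with $|\xi_s|<L$, then $F$ is a
hermitian form, diagonal in a basis of weight vectors independent of $\xi$.
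Exactly $L+\lceil\xi_s\rceil$ of its positive eigenvalues belong to the $s$th
coordinate.
\end{numlist}
\end{lemma}
\begin{proof} Write $z'=\phi_j(z)$. The map $z\mapsto w=\frac12(z+z')$ is a
homogeneous homeomorphism, and a diffeomorphism away from $0$. Define
$f_j(w)=\frac12\ip{iz,z'}$. Since $\ip{iz',dz'}=\ip{iz,dz}$, we have
$df_j=\ip{-i(z'-z),dw}$, i.e., $z'-z=i\nabla f_j(w)$. If a parameter varies
with $w$ fixed, then $\dot z'=-\dot z$, and so
\[
\dot f_j(w)=\tfrac12\ip{iz',\dot z'}-\tfrac12\ip{iz,\dot z}=H^j(z'),
\]
where $H^j$ is the hamiltonian of $\phi_j$. With indices modulo $M$, put
\[
F(z_1,\ldots,z_M)=\sum_j\Bigl(f_j\bigl(\tfrac12(z_j+z_{j+1})\bigr)
-\tfrac12\ip{iz_j,z_{j+1}}\Bigr).
\]
The gradient of $F$ in $z_j$ is $\frac12(g_j+g_{j-1})$, where
\[
g_j=\nabla f_j\bigl(\tfrac12(z_j+z_{j+1})\bigr)+i(z_{j+1}-z_j).
\]
As $M$ is odd, these gradients all vanish if and only if all the $g_j$ do,
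which proves (i). At a critical point, $\partial_rF=\sum_jH^j(z_{j+1})$, and
this is $H_r(z_1)$ by the chain rule, proving (ii).

For (iii), we have $f_j(w)=\sum_s\tan(\pi\xi_s/M)|w_s|^2$. Thus $F$ is
hermitian and invariant under cyclic shifts. It is diagonalized by the modes
$z_j=e^{2\pi ijk/M}\zeta$, where $|k|\leq L$ and $\zeta$ is a unit vector on
the $s$th axis. Its value on such a mode is
\[
M\cos^2(\pi k/M)\bigl(\tan(\pi\xi_s/M)-\tan(\pi k/M)\bigr),
\]
which is positive exactly when $k<\xi_s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AbMa} M. Abreu and L. Macarini, \emph{Contact homology of good toric
contact manifolds}, Compos. Math. \textbf{148} (2012).

\bibitem{Allais} S. Allais, \emph{On periodic points of Hamiltonian
diffeomorphisms of $\C P^d$ via generating functions}, J. Symplectic Geom.
\textbf{20} (2022).

\bibitem{Altmann} K. Altmann, \emph{Minkowski sums and homogeneous
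deformations of toric varieties}, T\^ohoku Math. J. \textbf{47} (1995).

\bibitem{ACGL} V. Apostolov, D. M. J. Calderbank, P. Gauduchon and
E. Legendre, \emph{Toric contact geometry in arbitrary codimension},
arXiv:1708.04942.

\bibitem{BKK} J. Bae, J. Kang and S. Kim, \emph{Rabinowitz Floer homology for
prequantization bundles and Floer Gysin sequence}, Math. Ann. (2024).

\bibitem{BZ} M. S. Borman and F. Zapolsky, \emph{Quasimorphisms on
contactomorphism groups and contact rigidity}, Geom. Topol. \textbf{19}
(2015).

\bibitem{Boyer} C. P. Boyer, \emph{Maximal tori in contactomorphism groups},
Differential Geom. Appl. \textbf{31} (2013).

\bibitem{BG} C. P. Boyer and K. Galicki, \emph{A note on toric contact
geometry}, J. Geom. Phys. \textbf{35} (2000).

\bibitem{BP} C. P. Boyer and J. Pati, \emph{On the equivalence problem for
toric contact structures on $S^3$-bundles over $S^2$}, Pacific J. Math.
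\textbf{267} (2014).

\bibitem{Cant} D. Cant, \emph{Contactomorphisms of the sphere without
translated points}, preprint (2022).

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and
back}, Colloquium Publications \textbf{59}, Amer. Math. Soc., 2012.

\bibitem{DGK} F. Ding, H. Geiges and O. van Koert, \emph{Diagrams for contact
$5$-manifolds}, J. London Math. Soc. \textbf{86} (2012).

\bibitem{EKP} Y. Eliashberg, S. S. Kim and L. Polterovich, \emph{Geometry of
contact transformations and domains: orderability versus squeezing}, Geom.
Topol. \textbf{10} (2006).

\bibitem{EP} Y. Eliashberg and L. Polterovich, \emph{Partially ordered groups
and geometry of contact transformations}, Geom. Funct. Anal. \textbf{10}
(2000).

\bibitem{Franz} M. Franz, \emph{The integral cohomology of toric manifolds},
Proc. Steklov Inst. Math. \textbf{252} (2006).

\bibitem{FPR} M. Fraser, L. Polterovich and D. Rosen, \emph{On Sandon-type
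metrics for contactomorphism groups}, Ann. Math. Qu\'e. \textbf{42} (2018).

\bibitem{Fulton} W. Fulton, \emph{Introduction to toric varieties}, Princeton
University Press, 1993.

\bibitem{Givental-Maslov} A. Givental, \emph{Nonlinear generalization of the
Maslov index}, Adv. Soviet Math. \textbf{1}, Amer. Math. Soc., 1990.

\bibitem{Givental-toric} A. Givental, \emph{A symplectic fixed point theorem
for toric manifolds}, The Floer memorial volume, Progr. Math. \textbf{133},
Birkh\"auser, 1995.

\bibitem{GKPS} G. Granja, Y. Karshon, M. Pabiniak and S. Sandon,
\emph{Givental's non-linear Maslov index on lens spaces}, Int. Math. Res. Not.
(2021).

\bibitem{HS} J. Hedicke and E. Shelukhin, \emph{Non-orderability and the
contact Hofer norm}, preprint (2024).

\bibitem{HuSw} C. Huneke and I. Swanson, \emph{Integral closure of ideals,
rings, and modules}, Cambridge University Press, 2006.

\bibitem{KKP} Y. Karshon, L. Kessler and M. Pinsonnault, \emph{A compact
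symplectic four-manifold admits only finitely many inequivalent toric
actions}, J. Symplectic Geom. \textbf{5} (2007).

\bibitem{Kouch} A. G. Kouchnirenko, \emph{Poly\`edres de Newton et nombres de
Milnor}, Invent. Math. \textbf{32} (1976).

\bibitem{Lerman-cuts} E. Lerman, \emph{Contact cuts}, Israel J. Math.
\textbf{124} (2001).

\bibitem{Lerman-toric} E. Lerman, \emph{Contact toric manifolds}, J.
Symplectic Geom. \textbf{1} (2003).

\bibitem{Lerman-tori} E. Lerman, \emph{Maximal tori in the contactomorphism
groups of circle bundles over Hirzebruch surfaces}, Math. Res. Lett.
\textbf{10} (2003).

\bibitem{Lerman-homotopy} E. Lerman, \emph{Homotopy groups of K-contact toric
manifolds}, Trans. Amer. Math. Soc. \textbf{356} (2004).

\bibitem{MP} A. Marinkovi\'c and M. Pabiniak, \emph{On displaceability of
pre-Lagrangian fibers in contact toric manifolds}, Internat. J. Math.
\textbf{27} (2016).

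\bibitem{Mats} H. Matsumura, \emph{Commutative ring theory}, Cambridge
University Press, 1986.

\bibitem{McDuff-probes} D. McDuff, \emph{Displacing Lagrangian toric fibers
via probes}, Proc. Sympos. Pure Math. \textbf{82}, Amer. Math. Soc., 2011.

\bibitem{McDuff-toric} D. McDuff, \emph{The topology of toric symplectic
manifolds}, Geom. Topol. \textbf{15} (2011).

\bibitem{PP} P. Popescu-Pampu, \emph{On the cohomology rings of
holomorphically fillable manifolds}, Contemp. Math. \textbf{475}, Amer. Math.
Soc., 2008.

\bibitem{Sandon} S. Sandon, \emph{A Morse estimate for translated points of
contactomorphisms of spheres and projective spaces}, Geom. Dedicata
\textbf{165} (2013).

\bibitem{Smale} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math.
\textbf{84} (1962).

\bibitem{Tervil} B. Tervil, \emph{Translated points for contactomorphisms of
prequantization spaces over monotone symplectic toric manifolds}, J.
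Symplectic Geom. \textbf{19} (2021).

\bibitem{Theret} D. Th\'eret, \emph{Rotation numbers of Hamiltonian isotopies
in complex projective spaces}, Duke Math. J. \textbf{94} (1998).

\end{thebibliography}

\end{document}
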